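\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\tdet}{\det\nolimits_\phi}
\newcommand{\Kuc}{K\"{u}\c{c}\"{u}ksakall{\i}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Schur's problem in two variables]{Schur's problem for finite bivariate polynomial mappings}
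\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The bivariate polynomial mappings associated with $A_2$, $B_2\cong C_2$ and $G_2$ permute $\F_q^2$ under known congruence conditions. We prove a converse. Up to polynomial automorphisms, a finite indecomposable mapping of the plane which permutes $\F_q^2$ for infinitely many residue fields of a number field is either a Dickson polynomial with a varying parameter or the mapping associated with a semisimple Lie algebra of rank two. This gives a permutation criterion for every such mapping. As an application, the analogue of Schur's conjecture holds for all finite bivariate mappings which are permutations modulo $p^2$ for infinitely many primes $p$.
\end{abstract}

\maketitle

\section*{Introduction}
A polynomial mapping $F:\A^n\to\A^n$ over a number field $K$ is called \textit{exceptional} if it permutes $\F_q^n$ for infinitely many primes $\mf p$ of $K$, where $\F_q$ is the residue field of $\mf p$. For $n=1$ these mappings are completely known. Let $D_k(x,u)$ be the Dickson polynomial, given by $D_k(z+u/z,u)=z^k+(u/z)^k$. It permutes $\F_q$ exactly when $k$ is prime to $q^2-1$, or to $q-1$ if $u=0$ \cite{lidlnied}. Conversely, Fried proved the conjecture of Schur that every exceptional polynomial is composed of linear and Dickson polynomials \cite{fried}. Guralnick, M\"uller and Saxl solved the same problem for rational functions \cite{gms}.

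In several variables, the basic examples come from Lie theory. Let $\mf g$ be a semisimple complex Lie algebra of rank $n$ with Cartan subalgebra $\mf h$, coroot lattice $Q^\vee$ and Weyl group $W$. The exponential orbit sums of the fundamental weights define a mapping $\varPhi_{\mf g}:\mf h/Q^\vee\to\C^n$, which is the quotient by $W$. Veselov \cite{veselov} and Hoffman and Withers \cite{hoffwith} showed that the relation
\[ \varPhi_{\mf g}(k\mathbf x)=P_{\mf g}^k(\varPhi_{\mf g}(\mathbf x)) \]
defines a polynomial mapping $P_{\mf g}^k$ with integer coefficients.

Lidl and Wells found the permutation criterion in type $A_n$ and conjectured that their mappings, with the linear ones, generate all exceptional mappings \cite{lidlwells}. \Kuc\ disproved this by showing that $P_{B_2}^k$ and $P_{G_2}^k$ permute $\F_q^2$ exactly when $k$ is prime to $q^4-1$ and $q^6-1$, respectively \cite{bivariate}. He later obtained a criterion for every simple $\mf g$, and expressed the expectation that the $P_{\mf g}^k$ and the linear mappings account for all exceptional mappings \cite{exceptionality}. The analogous polynomials of the second kind are examined in \cite{secondkind}. Each of these works tests a given family.

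In this paper, we start from an arbitrary bivariate mapping $F=(F_1,F_2)$ which is \textit{finite}, i.e.\ $K[x,y]$ is a finite module over $K[F_1,F_2]$. Equivalently, $F:\C^2\to\C^2$ is proper. Its \textit{degree} $d$ is that of the extension $K(x,y)/K(F_1,F_2)$. We call $F$ \textit{indecomposable} if $d>1$ and this extension has no proper intermediate field. Two mappings are \textit{equivalent} if they differ by polynomial automorphisms of the source and the target. There are infinitely many equivalence classes of finite mappings in each degree $d\geq3$ \cite{bisipolizzi}. Our main result puts no condition on the degree, and $F$ need not extend to $\PP^2$.

\begin{theorem}\label{main}
Let $F$ be a finite, indecomposable and exceptional bivariate polynomial mapping over $K$. Then there is an odd prime $\ell$ such that either
\begin{enumerate}
\item $F$ is equivalent over $K$ to $(D_\ell(x,u(y)),y)$ for some $u\in K[y]$, or
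\item $F$ is equivalent over $\bar K$ to $P_{\mf g}^\ell$, where $\mf g$ is $A_1\times A_1$, $A_2$, $B_2$ or $G_2$.
\end{enumerate}
Moreover, there is a character $\chi:\Gal(\bar K/K)\to\{\pm1\}$ with the following property. For all but finitely many $\mf p$, the mapping $F$ permutes $\F_q^2$ if and only if $\ell$ does not divide the corresponding entry below, where $\chi=\chi(\mf p)$.
\[\begin{array}{|c|c|c|c|c|c|}\hline
u=0&u\neq0&A_1\times A_1&A_2&B_2&G_2\\ \hline
q-1&q^2-1&(q^2-1)(q^2-\chi)&(q^2-1)(q^3-\chi)&q^4-1&q^6-1\\ \hline
\end{array}\]
\end{theorem}

Thus the two families of \cite{bivariate} complete the list. We deduce that every finite mapping of degree $d>1$ which is a permutation modulo $\mf p^2$ for infinitely many $\mf p$ is a composition of the mappings above, see Theorem~\ref{composition}. Two examples show that finiteness cannot be dropped and that $\mf p^2$ cannot be replaced by $\mf p$. We do not classify the finite exceptional mappings which factor through a singular surface, and we do not treat $n\geq3$.

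The proof studies $F$ on the tree of curves at infinity, a method which we take from Ramanujam \cite{ramanujam} and Favre and Jonsson \cite{favrejonsson}. In Section~\ref{sec:trees}, we obtain two product formulas for $d$ on this tree. They replace the $d$-cycle at infinity in Fried's proof. In Section~\ref{sec:group}, we combine them with a theorem of \cite{gms}, which depends on the classification of finite simple groups, to show that $d$ is $\ell$ or $\ell^2$. Section~\ref{sec:form} constructs suitable coordinates. The two degrees are settled in Sections~\ref{sec:one} and~\ref{sec:two}. Section~\ref{sec:comp} contains the application and the examples.

\section{The trees associated with a finite mapping}\label{sec:trees}
Let $F:X\to Y$ be a finite exceptional mapping, where $X=Y=\A^2$. We regard varieties over $\bar K\subset\C$. Let $Z$ be the normalization of $Y$ in the Galois closure of $\bar K(X)/\bar K(Y)$, so that $Y=Z/G$ and $X=Z/H$ for finite groups $H\subset G$. The group $\hat A=\Gal(\bar K(Z)/K(Y))$ permutes the set $\Omega$ of the $d$ embeddings of $K(X)$ into $\bar K(Z)$ over $K(Y)$. Let $A$ be the resulting permutation group. Then $G$ is a transitive normal subgroup of $A$, and $H$ is its stabilizer of the inclusion $\omega\in\Omega$. If $d>1$, then $F$ is indecomposable if and only if $A$ is primitive.

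We call a coset \textit{exceptional} if each of its elements has exactly one fixed point. For all but finitely many $\mf p$, the mapping $F$ permutes $\F_q^2$ if and only if a Frobenius coset of $\mf p$ in $\hat A/G=\Gal(\bar K/K)$ is exceptional. Indeed, this condition says that the diagonal is the only component of $X\times_YX$ preserved by Frobenius. It is necessary by the Lang--Weil estimate, and it is sufficient by \cite{fried74}, see also \cite{gtz}.

Fix an exceptional coset $G\phi$, with $\phi\omega=\omega$. If $U$ is a representation of a finite quotient of $\langle G,\phi\rangle$, then
\begin{equation}\label{eq:trace}
\tr(\phi\mid U^H)=\frac1{|G|}\sum_{\tau\in G\phi}|\Omega^\tau|\tr(\tau\mid U)=\tr(\phi\mid U^G).
\end{equation}
For permutation representations, this says that each $\phi$-stable $G$-orbit contains exactly one $\phi$-stable $H$-orbit. Suppose next that $\tau\in H\phi$ and $\tau\sigma\tau^{-1}=\sigma^k$. Then $\tau$ acts on the orbit $\langle\sigma\rangle\omega$ as multiplication by $k$, with a single fixed point. Hence
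\begin{equation}\label{eq:orbit}
|\langle\sigma\rangle\omega|\ \text{ is prime to }\ k(k-1).
\end{equation}

Choose a completion $\bar Y$ of $Y$ by successively blowing up Galois stable finite sets of points at infinity of $\PP^2$. Let $\bar X$ and $\bar Z$ be its normalizations in $\bar K(X)$ and $\bar K(Z)$. We arrange that the boundary of $\bar Y$ and the branch curve of $F$ together have normal crossings at each boundary point. We also arrange that the line at infinity of $X$, called the \textit{root}, appears on $\bar X$. Then the minimal resolution $\tilde X$ of $\bar X$ is obtained from $\PP^2$ by blowing up Galois stable sets at infinity. In particular, the boundary curves of $\bar X$ are rational.

Let $\Gamma_Z$ be the dual graph of the boundary of $\bar Z$. Its vertices $z$ correspond to the boundary curves $E_z$, and its edges are the points above the nodes of the boundary of $\bar Y$. The dual graphs $\Gamma_X=\Gamma_Z/H$ and $\Gamma_Y=\Gamma_Z/G$ are trees. A \textit{cell} is a vertex or an edge. For a cell $z$ of $\Gamma_Z$, let $G_z$ and $H_z$ be its stabilizers. The cells of $\Gamma_X$ above the image of $z$ in $\Gamma_Y$ correspond to the orbits of $G_z$ on $\Omega$. The \textit{degree} of such a cell is the size of its orbit.

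For a vertex $z$, the inertia group $I_z$ is cyclic and central in $G_z$. If $z$ lies above $w\in\Gamma_X$ and $v\in\Gamma_Y$, then the ramification index of $F$ along $E_w$ is $e_w=|I_z\omega|$. The mapping $\bar X\to\bar Y$ is locally toric along the boundary. This gives two standard facts.
\begin{enumerate}
\item[(a)] An edge $\epsilon$ at $w$ has degree $e_wm$, where $m$ is the ramification index of $E_w\to E_v$ at $\epsilon$. The degrees of the edges at $w$ above a given edge at $v$ add up to $\deg w$.
\item[(b)] The singular points of $\bar X$ lie above crossing points. At a point of local degree $n$ whose two branches have ramification indices $e$ and $e'$, the resolution is a chain with determinant $\pm ee'/n$.
\end{enumerate}

Let $T$ be the part of $\Gamma_X$ fixed by $\phi$. It contains the root, so it is a tree. By \eqref{eq:trace}, it is mapped isomorphically onto the fixed part of $\Gamma_Y$. Let $\val(w)$ denote the valency of $w$ in $T$.

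\begin{lemma}\label{products}
Let $w$ and $\epsilon$ run over the vertices and the edges of $T$. Then, for some positive integer $N$,
\[ d=\frac{\prod_w\deg w}{\prod_\epsilon\deg\epsilon}\qquad\text{and}\qquad Nd=\prod_w e_w^{\,2-\val(w)}. \]
\end{lemma}
\begin{proof}
We use the twisted determinant which underlies equivariant torsion \cite{lottroth}. Let $\phi$ act with finite order on a real vector space $U$, with eigenspaces $U_\zeta\subset U\otimes\C$. For an invertible operator $M$ commuting with $\phi$, put
\[ \tdet M=\prod_\zeta|\det(M\mid U_\zeta)|^{\operatorname{Re}\zeta}. \]
This is multiplicative, and it equals $1$ if all eigenvalues of $M$ are $\pm1$. If $M$ is block diagonal and $\phi$ permutes the blocks, then only the stable blocks contribute, because the $n$th roots of a number add up to zero for $n>1$. Now suppose that $\langle G,\phi\rangle$ acts orthogonally on $U$, and that $M$ is symmetric, equivariant and invertible on $U^H$. Applying \eqref{eq:trace} to each eigenspace of $M$, we obtain
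\begin{equation}\label{eq:det}
\tdet(M\mid U^H)=\tdet(M\mid U^G).
\end{equation}

Orient $\Gamma_Y$ away from a fixed vertex $v_0$ and lift the orientation to $\Gamma_Z$. Let $C_0$ and $C_1$ be the real chain groups of $\Gamma_Z$, with the cells as orthonormal bases. Extend the boundary map to $\partial:C_1\oplus\R\to C_0$ by sending $1$ to the average of the vertices above $v_0$. On $H$-invariants, use the bases of orbit averages. The vector of a cell $c$ of $\Gamma_X$ has squared length $1/n_c$, where $n_c$ is the number of cells above $c$.

In these bases $\partial$ is the boundary map of the tree $\Gamma_X$, with an extra $\phi$-invariant column of sum one. A unipotent change of basis replaces this column by the root. If each edge is matched with its endpoint farther from the root, the matrix becomes triangular with diagonal entries $\pm1$. Thus $\tdet(\partial^*\partial)=\prod n_\epsilon/\prod n_w$ on $H$-invariants. The same computation applies to $G$, and it multiplies each $n_c$ by $d/\deg c$. Since $T$ has one more vertex than edges, the first formula follows from \eqref{eq:det}.

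Passing from strict to total transforms is a unipotent change of basis. Hence the intersection matrices of the boundaries of $\bar Y$ and $\tilde X$ have $\tdet=1$. Another unipotent change splits the latter matrix into those of the resolution chains and the rational intersection matrix $Q$ of the boundary of $\bar X$. At a fixed singular point, $\phi$ does not interchange the two branches, so it preserves each curve of the chain. By (b),
\[ \tdet Q=\frac1N\prod_{\epsilon=ww'}\frac{\deg\epsilon}{e_we_{w'}}, \]
where $N$ comes from the fixed singular points which are not edges.

Let $M$ be the intersection matrix of the boundary of $\bar Z$, acting on $C_0$. By the projection formula, its entries on $C_0^H$, in the basis of orbit sums, are
\[ \frac{|H_z|}{|I_z\cap H|}\,(E_w\cdot E_{w'})\,\frac1{|I_{z'}\cap H|}, \]
where $z$ and $z'$ lie above $w$ and $w'$. The same holds for $G$. Thus \eqref{eq:det} gives $\tdet Q=\prod_w(\deg w)/e_w^2$. Comparing the two expressions and using the first formula, we get the second one.
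\end{proof}

We say that a cell of $\Gamma_Y$ is \textit{$n$-divisible} if $n$ divides the degree of every cell of $\Gamma_X$ above it. By (a), the endpoints of an $n$-divisible edge are $n$-divisible.

\begin{lemma}\label{convex}
Every cell on the path between two $n$-divisible vertices is $n$-divisible.
\end{lemma}
\begin{proof}
Let $\epsilon$ be an edge of $\Gamma_X$ above an edge of the path, and choose one component of $\Gamma_X\setminus\epsilon$. Let $m(v)$ be the sum of the degrees of the vertices above $v$ in this component. By (a), the function $m$ changes by $\pm\deg\epsilon$ across the image of $\epsilon$, and it does not change across any other edge. Its values at both ends of the path are divisible by $n$. Hence so is $\deg\epsilon$.
\end{proof}

We can now bound $d$ in terms of cyclic subgroups of $G$.

\begin{theorem}\label{bound}
The degree $d$ is odd. Moreover, let $p$ be an odd prime and let $s\geq0$ be an integer. Suppose that every cyclic $p$-subgroup $\langle\sigma\rangle$ of $G$ normalized by an element of $H\phi$ has the following properties:
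\begin{enumerate}
\item if $\sigma$ has a fixed point in $\Omega$, then it fixes $\omega$;
\item $\sigma^{p^s}$ fixes $\omega$.
\end{enumerate}
Then $\ord_p d\leq2s$.
\end{theorem}
\begin{proof}
Let $z$ lie above a vertex $w$ of $T$. Some element of $H\phi$ fixes $z$, and it normalizes every subgroup of $I_z$. So $e_w$ is odd by \eqref{eq:orbit}, and $d$ is odd by Lemma~\ref{products}.

For $j\geq1$, let $W_j$ be the set of vertices $w$ of $T$ with $p^j\mid e_w$. It is empty for $j>s$ by (2). By Lemma~\ref{products}, it is enough to show that $\sum_{w\in W_j}(2-\val(w))\leq2$ when $W_j$ is not empty.

Let $w\in W_j$. By (1), every point stabilizer in the Sylow $p$-subgroup of $I_z$ fixes $\omega$. So all orbits of $I_z$ have size divisible by $p^j$, and the image of $w$ is $p^j$-divisible. Let $C$ be the subtree of $T$ spanned by $W_j$. By Lemma~\ref{convex}, the images of all its edges are $p^j$-divisible.

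Let $w$ be a vertex of $C$ outside $W_j$, with image $v$. By (a), each edge of $C$ at $w$ gives a point of $E_v$ above which all ramification indices of $E_w\to E_v$ are divisible by $p$. Since $E_w$ is rational and $p\geq3$, the Riemann--Hurwitz formula allows at most two such points. Therefore
\[ \sum_{w\in W_j}(2-\val(w))\leq\sum_{w\in C}(2-\val_C(w))=2.\qedhere \]
\end{proof}

\section{The monodromy group}\label{sec:group}
From now until the end of Section~\ref{sec:two}, we assume that $F$ is indecomposable. We first show that $A$ is an affine group. For this we need the part of \cite[Theorem~1.5]{gms} which concerns odd degrees.

\begin{theorem}[\cite{gms}]\label{gmslist}
Let $R$ be a primitive group of odd degree on a set $\Delta$, with nonabelian simple socle $L$. Suppose that some coset of $L$ in $R$ is exceptional. Then $L$ is of Lie type in odd characteristic $p$, and its point stabilizer $L_0$ is one of the following.
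\begin{enumerate}
\item[(i)] $L=\PSL_2(p^f)$ with $f$ even, and $L_0$ is dihedral of order $p^f-1$.
\item[(ii)] $L=\PSL_2(3^f)$ with $f\geq3$ odd, and $L_0$ is dihedral of order $3^f+1$.
\item[(iii)] $L_0$ is the centralizer of a field automorphism $\psi$ of prime order $r$. Either $L=\PSL_2(p^f)$ and $r=p$, or else $r\geq5$, $r\nmid p(p-1)$, and $r>n$ when $L$ is linear or unitary of dimension $n$.
\end{enumerate}
\end{theorem}

In Lie rank at least two, the conditions given in \cite{gms} for odd $p$ are that $r\geq5$, $r\neq p$, and no $L$-class of elements of order $r$ is stable under $\operatorname{Aut}(L)$. They imply those in (iii). If $r\leq n$, the permutation matrix of an $r$-cycle has a stable class. If $\zeta\in\F_p^*$ has order $r$, so does the product $\prod\alpha^\vee(\zeta)$ over the positive coroots. Note that $p$ divides $|\Delta|$ in all three cases.

\begin{lemma}\label{simple}
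In Theorem~\ref{gmslist}, let $L\tau$ be an exceptional coset and let $\langle\sigma\rangle$ be a $p$-subgroup of $R$ normalized by $\tau$. Then either $\sigma$ fixes the fixed point of $\tau$, or we are in case \textup{(ii)} and $\sigma$ has order $3$ and no fixed point.
\end{lemma}
\begin{proof}
Write $\tau\sigma\tau^{-1}=\sigma^k$. As in \eqref{eq:orbit}, we are done if $k\equiv1\pmod p$. Otherwise $\sigma$ lies in the commutator subgroup of $R$. If $L=\PSL_2(p^f)$, whose outer automorphism group is abelian, it follows that $\sigma\in L$ and $\sigma^p=1$.

In cases (i) and (ii), the order of $L_0$ is prime to $p$. So $\sigma$ is trivial or has no fixed point. This settles (ii). In case (i), $k$ is a square in $\F_{p^f}$, so $\sigma^k$ is conjugate to $\sigma$ in $L$. Then $\sigma$ commutes with an element of $L\tau$ and fixes its unique fixed point. Thus $\sigma=1$.

Consider case (iii). We refer to \cite{gls} for the automorphisms of $L$. Write the group of inner-diagonal automorphisms as $\hat L=\GG^{\Psi^r}$, where $\GG$ is a simple algebraic group of adjoint type and $\Psi$ is a Steinberg endomorphism inducing $\psi$. The conditions on $r$ make $1+\Psi+\dots+\Psi^{r-1}$ invertible on the center of the simply connected cover of $\GG$. Hence $\hat L=L\GG^\Psi$. By Lang's theorem, the elements of order $r$ in $\hat L\psi$ are conjugate under $\hat L$, and so under $L$. We may therefore identify $\Delta$ with the set of these elements, on which $R$ acts by conjugation, and assume that $\psi$ is the fixed point of $\tau$. By its uniqueness, the centralizer $C_{\hat L}(\tau)$ lies in $\GG^\Psi$. It has no element $y$ of order $r$, since $y\psi$ would be a second fixed point.

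We claim that $\psi\in\langle\tau\rangle$. Extend $\tau$ to a bijective endomorphism of $\GG$ commuting with $\Psi$. The abelian group $\langle\tau,\Psi\rangle$ has rank one. So it equals $\langle\Theta\rangle\times\langle\gamma\rangle$, where $\Theta$ is a Steinberg endomorphism and $\gamma$ is an algebraic automorphism of finite order. This order is prime to $r$, because a power of $\gamma$ of order $r$ would be inner and would give an element $y$ as above. If the claim fails, then $\langle\tau,\Psi^r\rangle$ has index $r$, so it equals $\langle\Theta^r,\gamma\rangle$. The inclusion $C_{\hat L}(\tau)\subset\GG^\Psi$ now says that $\Theta$ and $\Theta^r$ have the same fixed points on $\GG^\gamma$. This is impossible, since $\GG^\gamma$ has positive dimension \cite[\S10]{steinberg}.

Thus $\psi$ normalizes $\langle\sigma\rangle$. The automorphism group of $\langle\sigma\rangle$ has order prime to $r$, since either $r\nmid p(p-1)$, or $r=p$ and $\sigma^p=1$. Hence $\sigma$ commutes with $\psi$, as required.
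\end{proof}

\begin{theorem}\label{affine}
There is an odd prime $\ell$ such that $\Omega$ is a vector space $V$ of dimension one or two over $\F_\ell$, with origin $\omega$. We have $A=V\rtimes A_0$ and $G=V\rtimes H$, where $A_0\subset\GL(V)$ is irreducible and the order of $H$ is prime to $\ell$.
\end{theorem}
\begin{proof}
Suppose that $A$ is not affine. Since $d$ is odd, the O'Nan--Scott theorem gives $\Omega=\Delta^t$ and $A\subset R\wr S_t$. Here $t\geq1$, the group $R$ is primitive with nonabelian simple socle $L$, and $L^t\subset G$. Let $\tau\in H\phi$. For $g\in A$, let $g_i$ be the action on the $i$th factor of the least positive power of $g$ preserving that factor. The number of fixed points of $g$ is the product of those of the $g_i$, with one $i$ from each cycle. Since $L^t\tau$ is exceptional, so is each $L\tau_i$. Hence Theorem~\ref{gmslist} applies.

Let $\langle\sigma\rangle$ be a $p$-subgroup of $G$ normalized by $\tau$. Then $\tau_i$ normalizes $\langle\sigma_i\rangle$. We claim that if each $\sigma_i$ fixes the coordinate $\omega_i$, then $\sigma$ fixes $\omega$. Let $J_i$ be the group induced on the $i$th factor by its stabilizer in $\langle\sigma,\tau\rangle$. As $J_i/\langle\sigma_i\rangle$ is cyclic, the subgroup $\langle\sigma_i,\tau_i\rangle$ is normal in $J_i$. So its unique fixed point $\omega_i$ is the unique fixed point of $J_i$. Since $\sigma$ permutes the groups $J_i$, the claim follows.

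In cases (i) and (iii), Lemma~\ref{simple} now shows that Theorem~\ref{bound} applies with $s=0$. This contradicts $p\mid d$. In case (ii), if $\sigma$ has a fixed point, then so does each $\sigma_i$, and $\sigma$ fixes $\omega$. Moreover, $\sigma$ permutes the factors with order $3^j\leq t$, and $\sigma^{3^{j+1}}$ fixes $\omega$ by Lemma~\ref{simple}. Theorem~\ref{bound} gives $27^t\leq(3t)^2$, which is false.

So $A=V\rtimes A_0$, where $A_0$ is irreducible on a vector space $V\subset G$ over $\F_\ell$, and $\ell$ is odd. No $\tau\in H\phi$ has the eigenvalue $1$. Hence every nonempty $\tau$-stable affine subspace contains $0$, and condition (1) of Theorem~\ref{bound} holds. Let $\sigma$ be an $\ell$-element with $\tau\sigma\tau^{-1}=\sigma^k$. Regard both as linear maps of $V\oplus\F_\ell$, with $\omega=(0,1)$, and put $\nu=\sigma-1$. The vectors $\nu^i\omega$ with $i\geq1$ lie in $V$, and $\tau\nu^i\omega\equiv k^i\nu^i\omega$ modulo the later ones. Since $k^{\ell-1}=1$, we must have $\nu^{\ell-1}\omega=0$. So $\sigma^\ell$ fixes $\omega$, and Theorem~\ref{bound} gives $d\leq\ell^2$.

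If $\ell$ divides $|H|$, then $\dim V=2$ and $H$ contains a transvection. By irreducibility, it contains two transvections with different axes, and these generate $\SL_2(\F_\ell)$. Then $G$ is doubly transitive, so it has no exceptional coset.
\end{proof}

\begin{lemma}\label{split}
Let $S$ be a subgroup of $G$ and put $V_S=S\cap V$. Every orbit of $S$ has size divisible by $|V_S|$, and some orbit is a coset of $V_S$. If an element of $H\phi$ normalizes $S$, then $S\omega=V_S$, and every point stabilizer in $S$ is conjugate in $S$ to a subgroup of $S\cap H$.
\end{lemma}
\begin{proof}
The orbits are unions of cosets of $V_S$. A group of affine maps of order prime to $\ell$ fixes the barycenter of any of its orbits. So $S/V_S$ has a fixed point on $V/V_S$. If $\tau\in H\phi$ normalizes $S$, then these fixed points form a $\tau$-stable affine subspace, which contains $0$. Finally, a point stabilizer in $S$ has order prime to $\ell$, so it fixes a point of $V_S=S\omega$.
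\end{proof}

\section{The leading form}\label{sec:form}
In this section, we find coordinates in which the weighted leading form of $F$ is again finite of degree $d$. We use two facts about a normal surface $S$ with an irreducible curve $E$. First, the pair $(S,E)$ is purely log terminal (plt) at a point of $E$ if and only if, on the minimal resolution, $E$ is smooth and the exceptional curves form a possibly empty chain of rational curves meeting $E$ transversally at one end \cite[Theorem~4.15]{km}. Second, if $\pi:S'\to S$ is finite and surjective and $(S',\pi^{-1}(E))$ is plt, then so is $(S,E)$ \cite[Proposition~5.20]{km}.

We call a boundary curve of a completion of $\A^2$ \textit{good} if all other boundary curves can be contracted analytically and the resulting pair is plt. This depends only on the valuation defined by the curve.

\begin{lemma}\label{good}
There is a vertex $w$ of $\Gamma_X$ of degree $d$, stable under $\Gal(\bar K/K)$, such that $E_w$ and its image $E_v$ are good.
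\end{lemma}
\begin{proof}
By Lemma~\ref{split}, the degree of a cell of $T$ is a power of $\ell$ which divides the degree of every cell with the same image. By Lemma~\ref{convex}, the cells of $T$ of degree divisible by $\ell^j$ form a subtree, if there are any. Each such subtree with $j\geq1$ contributes one factor $\ell$ to the first formula of Lemma~\ref{products}. So some vertex has degree $d$. By Lemma~\ref{convex} again, the cells of $\Gamma_X$ of degree $d$ form a subtree. Let $w$ be its vertex nearest to the root. It is Galois stable.

If $w$ is the root, then $E_w$ is good. Otherwise, consider the shortest sequence of blow-ups of $\PP^2$ which produces $E_w$. By induction on its length, $E_w$ meets the rest of the boundary in at most two points. The branch at one of them contains the root. The other branch, if present, is a contractible chain attached at one end. Both points are fixed by $\phi$. So we only need to examine the branch containing the root.

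We do this on $\bar X$. Let $\beta_0$ be that branch, attached to $E_w$ at the edge $\epsilon_0$. Since $\deg\epsilon_0<d$, there is another edge $\epsilon_1$ at $w$ with the same image. It is not fixed by $\phi$, because $\epsilon_0$ is. Hence its branch $\beta_1$ contracts to a point at which the surface and $E_w$ are smooth. As $E_w$ is the only curve above $E_v$, both $\beta_0$ and $\beta_1$ are connected components of the preimage of one branch $\beta$ at $E_v$.

Take a small neighborhood of $\beta$, and let $U$ be a component of its preimage in $\bar Z$ lying above $\beta_0$. The stabilizer $S\subset G$ of $U$ is normalized by an element of $H\phi$. The corresponding neighborhoods of $\beta_0$ and $\beta_1$ are $U/(S\cap H)$ and $U/S_1$, where $S_1$ is a point stabilizer in $S$. By Lemma~\ref{split}, we may assume $S_1\subset S\cap H$. This gives a finite map from the second neighborhood onto the first, over $\bar Y$. Hence $\beta_0$ is negative definite, and its contraction is a finite image of a smooth pair. So $E_w$ is good.

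The boundary curves other than $E_v$ pull back to those other than $E_w$. So they can be contracted too, and $F$ induces a finite map between the contracted surfaces. Thus $E_v$ is good.
\end{proof}

\begin{lemma}\label{weights}
Let $E$ be a good and Galois stable boundary curve. There are coordinates $x,y$ on $\A^2$, defined over $K$, in which $\delta=-\ord_E$ is a weighted degree with positive coprime weights.
\end{lemma}
\begin{proof}
Let $(S,E)$ be the contracted pair. A polynomial without a pole along $E$ is constant. So we can choose coordinates over $K$ with $\delta(x)+\delta(y)$ minimal. Write $\delta(x):\delta(y)=m:n$ in lowest terms. If $x^n/y^m$ is not constant on $E$, then $\delta$ is a weighted degree, and the weights are coprime because the value group is $\Z$.

Suppose that $x^n/y^m$ restricts to a constant $c$. Then $c\in K^*$ by Galois stability. If $m=1$, we could replace $y$ by $cy-x^n$ and lower the sum. So $m\geq2$, and likewise $n\geq2$. The line at infinity $E_0$ of $\PP(1,m,n)$ carries two singular points, and $\ord_E$ is centered at a third point of $E_0$. Resolve the two singular points minimally, after which $E_0^2\leq\frac1{mn}-\frac1m-\frac1n<0$. Then blow up the successive centers of $\ord_E$ until $E$ appears. Every boundary curve other than $E$ now has self-intersection at most $-2$. So we have obtained the minimal resolution of $S$. But $E_0$ meets three other boundary curves, which contradicts the plt property.
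\end{proof}

Fix $w$ and $v$ as in Lemma~\ref{good} and put $\delta=-\ord_{E_w}$. By Lemma~\ref{weights}, there are coordinates $x_1,x_2$ on $X$ and $y_1,y_2$ on $Y$, all over $K$, in which $\delta$ and its restriction are weighted degrees. Write $F=(F_1,F_2)$ in these coordinates, and put
\[ a_i=\delta(x_i),\qquad b_i=\delta(y_i)=\delta(F_i),\qquad a_1\geq a_2. \]
Then $\gcd(a_1,a_2)=1$ and $\gcd(b_1,b_2)=e_w$. Let $F^0$ be the pair of leading forms of $F_1$ and $F_2$.

Each vertex $z$ of $\Gamma_Z$ above $v$ lies above $w$ and gives an extension $\delta_z$ of $\delta$ to $\bar K(Z)$. Put $\|f\|=\max_z\delta_z(f)$ for $f\in\mc O(Z)$. The $j$th elementary symmetric function of the conjugates of $f$ has degree at most $j\|f\|$. Therefore
\begin{equation}\label{eq:integral}
\text{if $\delta_z(f)=\|f\|$, the leading term of $f$ at $z$ is integral over $\bar K[y_1,y_2]$.}
\end{equation}
Taking $f=x_i$, we see that $F^0$ is finite. Let $\mc K_z$ be the fraction field of the graded ring of $\delta_z$. The group $G_z$ acts faithfully on $\mc K_z$, and the fixed fields of $G_z$ and $H_z$ are the function fields of the target and the source of $F^0$. So the monodromy group of $F^0$ is $G_z$, acting transitively on $\Omega$.

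A \textit{ray} is an orbit of the weighted action of $\C^*$ on $\C^2\setminus\{0\}$, and its \textit{order} is the order of its stabilizer. The two axes of the source have orders $a_1$ and $a_2$, and its other rays have order $1$. The axes of the target have orders $b_1$ and $b_2$.

Let $\rho$ be a ray of the target. A punctured tubular neighborhood of $\rho$ has fundamental group $\Z^2$, whose image is an abelian subgroup $S_\rho$ of $G_z$. The rays $\rho'$ above $\rho$ under $F^0$ correspond to the orbits of $S_\rho$. The ratio of the orders of $\rho$ and $\rho'$ is the degree of $\rho'\to\rho$. Using the surjection $\Z^2\to\pi_1(\rho)=\Z$, we see that this ratio is the order of a cyclic quotient of the group induced by $S_\rho$ on the orbit.

\begin{lemma}\label{degrees}
We have $b_1b_2=da_1a_2$. Each $b_i$ equals $c_i$ or $\ell c_i$ for some $c_i\in\{1,a_1,a_2\}$.
\end{lemma}
\begin{proof}
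The first assertion is B\'ezout's theorem for $F^0$. Let $\rho$ be an axis. By Lemma~\ref{split}, the abelian group $S_\rho$ induces an elementary abelian $\ell$-group on some orbit. The ratio for this orbit is $1$ or $\ell$.
\end{proof}

\section{The family associated with $A_1$}\label{sec:one}
In prime degree, Lemma~\ref{degrees} reduces the problem to one variable.

\begin{theorem}\label{mainone}
If $d=\ell$, then $F$ is equivalent over $K$ to $(D_\ell(x,u(y)),y)$ for some $u\in K[y]$, and the criterion of Theorem~\ref{main} holds.
\end{theorem}
\begin{proof}
Suppose that both $b_i$ exceed $a_1$. Then $b_i=\ell c_i$ and $b_1c_2=b_2c_1=a_1a_2$. Hence $c_i<a_2$, so $c_1=c_2=1$ and $\ell=a_1a_2$ with $a_2>1$. This is impossible. So we may assume that $b_2\leq a_1$, which means that $F_2=cx_1+g(x_2)$ with $c\in K$.

If $c\neq0$ or $\deg g=1$, then $F_2$ is part of a coordinate system. Otherwise $F_2=g(x_2)$, and $\deg g=\ell$ because it divides $d$. In that case $b_2=\ell a_2$ and $b_1=a_1$. So $F_1=c'x_1+g'(x_2)$ with $c'\neq0$, and $F_1$ is part of a coordinate system.

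Thus $F$ is equivalent over $K$ to $(P(x,y),y)$. By finiteness, we may take $P$ monic of degree $\ell$ in $x$. Over an algebraic closure of $K(y)$, its monodromy group is a subgroup of the solvable group $G$. A polynomial of prime degree with solvable monodromy is linearly related to a power or a Chebyshev polynomial \cite{ritt}. Hence $P=D_\ell(x+\beta,u)+\gamma$. The coefficients of $x^{\ell-1}$, $x^{\ell-2}$ and $1$ show in turn that $\beta$, $u$ and $\gamma$ lie in $K[y]$. Triangular automorphisms remove $\beta$ and $\gamma$. The criterion now follows from the one for Dickson polynomials.
\end{proof}

\section{The families associated with the rank-$2$ algebras}\label{sec:two}
Suppose now that $d=\ell^2$. Our aim is to show that $Z$ is a torus. By Lemma~\ref{degrees}, we have $b_i\leq\ell a_1$ and $b_1b_2=\ell^2a_1a_2$. Therefore
\begin{equation}\label{eq:weights}
\min(b_1,b_2)\geq\ell a_2\qquad\text{and}\qquad b_1+b_2\leq\ell(a_1+a_2).
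\end{equation}
The same lemma gives $\ord_\ell b_i\leq1+\ord_\ell(a_1a_2)$, so $\ell$ divides both $b_i$.

Let $z$ lie above $w$. The transitive group $G_z$ contains the normal Sylow subgroup $V$, which is its own centralizer. So $I_z$ is a line in $V$, and $\gcd(b_1,b_2)=\ell$. If $G_z=G$, then $z$ is the only vertex above $v$ and $I_z$ is normal in $A$, contrary to irreducibility. Thus $G_z\neq G$, and in particular $H\neq1$.

Let $Z^*$ be the normalization in $\bar K(Z)$ of the completion $\PP(1,b_1/\ell,b_2/\ell)$ of $Y$. Its reduced boundary $E$ is ample, hence connected. It is reducible because $G_z\neq G$.

\begin{lemma}\label{canonical}
We have $K_{Z^*}+E\sim_{\Q}-cE$ for some $c\geq0$. Moreover $|H_z|\leq2$. If $|H_z|=2$, then $G_z$ is the direct product of $I_z$ and a dihedral group of order $2\ell$.
\end{lemma}
\begin{proof}
Let $h_j=0$ be the components of the branch curve in $Y$, and let $m_j$ be the orders of their inertia groups. A nontrivial element of $G$ fixes at most $\ell$ points. So the $j$th inertia group has at most $d-(d-\ell)(1-1/m_j)$ orbits, and the norm of the Jacobian of $F$ vanishes to order at least $(d-\ell)(1-1/m_j)$ along $h_j=0$. This norm has degree $d(b_1+b_2-a_1-a_2)$, which is at most $(d-\ell)(b_1+b_2)$ by \eqref{eq:weights}. Hence
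\[ \sum_j(1-1/m_j)\,\delta(h_j)\leq b_1+b_2. \]
The first assertion follows from the ramification formula.

Since $E$ is connected and reducible, we get
\[ (K_{Z^*}+E_z)\cdot E_z<(K_{Z^*}+E)\cdot E_z\leq0. \]
By adjunction on the minimal resolution, $E_z$ is rational. So $G_z/I_z$ acts faithfully on $\PP^1$, and $H_z$ acts on the rotation group $V/I_z$ by $\pm1$. The remaining assertions follow, because $H_z$ centralizes $I_z$ and has order prime to $\ell$.
\end{proof}

\begin{lemma}\label{gap}
If $f\in\mc O(Z)$ is invariant under $V$ and $\|f\|<\ell a_2$, then $f$ is constant.
\end{lemma}
\begin{proof}
Suppose not. Then $s=\|f\|$ is positive, since $Z^*$ is normal and projective. Choose $z$ with $\delta_z(f)=s$. As $f$ is invariant under $I_z$, we have $\ell\mid s$. The leading term $f^0$ lies in $\mc K_z^V$, which has degree $|H_z|$ over $\bar K(y_1,y_2)$. By \eqref{eq:integral}, its trace is a homogeneous polynomial of degree $s<\min(b_1,b_2)$, so it vanishes.

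Hence $|H_z|=2$, and $(f^0)^2$ is a homogeneous polynomial of degree less than $2\min(b_1,b_2)$. It is therefore linear in $y_1$ and $y_2$. Say $b_1=2s$. Then $b_2/\ell$ is odd, being prime to $b_1/\ell$, and it exceeds $s/\ell\geq1$. In particular $(f^0)^2$ is a constant multiple of $y_1$.

Let $\rho$ be the ray $y_1=0$, whose order is $b_2$. Since $\mc K_z$ contains $\sqrt{y_1}$, the abelian group $S_\rho$ has even order. By Lemma~\ref{canonical}, this order divides $2\ell$. So there are at least two rays above $\rho$, and each has order divisible by $b_2/\ell>1$. But distinct rays of the source have coprime orders.
\end{proof}

\begin{lemma}\label{units}
The ring $\mc O(Z)$ contains two algebraically independent units which are eigenfunctions of $V$.
\end{lemma}
\begin{proof}
There is an element $g\in H$ of prime order $k$ without the eigenvalue $1$. If $H\cap\SL(V)\neq1$, any element of prime order in this group will do. Otherwise $H$ is cyclic, and a subgroup of prime order is normal in $A_0$, so it fixes no nonzero vector. Since $k$ divides $\ell^2-1$, we have $k<\ell$.

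Write $x_2$ as a sum of eigenfunctions of $V$. Each summand $\theta$ is a linear combination of conjugates of $x_2$, so $\|\theta\|\leq a_2$. By Lemma~\ref{gap}, some nonzero summand $\theta$ has a nontrivial character. The product $\prod_{i=0}^{k-1}g^i\theta$ is invariant under $V$, because $1+g+\dots+g^{k-1}=0$. It is a nonzero constant by Lemma~\ref{gap}. Thus $\theta$ is a unit. The characters of $V$ afforded by units form an $A_0$-stable subspace. By irreducibility, every character is afforded by a unit.

Suppose that all these units are algebraic over $\bar K[\theta]$. The elements of $\mc O(Z)$ algebraic over $\bar K[\theta]$ then form the coordinate ring of a smooth affine curve $C$ with an action of $G$. The group $V$ acts faithfully, and hence so does $G$. The curves $C/H$ and $C/G$ are dominated by $\A^2$, so they are affine lines. Thus $G$ is the monodromy group of a polynomial of degree $\ell^2$ and contains an $\ell^2$-cycle. This is impossible, since its Sylow subgroup is $V$.
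\end{proof}

The next argument is in the spirit of Iitaka's characterization of quasi-abelian surfaces \cite{iitaka}.

\begin{lemma}\label{torus}
The surface $Z$ is a torus, and $V$ is its group of translations of order dividing $\ell$.
\end{lemma}
\begin{proof}
Let $\theta_1,\theta_2$ be as in Lemma~\ref{units}, and put $\eta=d\log\theta_1\wedge d\log\theta_2$. The divisor $\operatorname{div}(\eta)+E$ is effective, so it is zero by Lemma~\ref{canonical}. Hence the forms $d\log\theta_i$ are a basis of the logarithmic $1$-forms wherever $Z^*$ and $E$ are smooth. The two dual vector fields commute, are tangent to $E$, and extend to $Z^*$ by normality. They integrate to an action of $\C^2$ on $Z^*$ preserving the smooth locus $Z'$ of $Z$.

All orbits in $Z'$ are open, so the action on $Z'$ is transitive. It follows that $(\theta_1,\theta_2):Z'\to(\C^*)^2$ is a finite unramified covering, and $Z'$ is a torus. Since $Z$ is normal and affine, $Z=Z'$. The group $V$ multiplies each $\theta_i$ by scalars, so it acts trivially on the character lattice. Thus it consists of translations.
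\end{proof}

We are ready to complete the proof of Theorem~\ref{main}.

\begin{theorem}\label{maintwo}
If $d=\ell^2$, then $F$ is equivalent over $\bar K$ to $P_{\mf g}^\ell$ for a semisimple Lie algebra $\mf g$ of rank two, and the criterion of Theorem~\ref{main} holds.
\end{theorem}
\begin{proof}
The group $H$ acts faithfully on $V$, so it contains no nontrivial translation of $Z$. Its lifts to the universal cover $\C^2$ form a group $\tilde W$ of affine maps with translation lattice $\pi_1(Z)$. The finite group $H$ fixes a point in the quotient of $Z$ by its maximal compact subgroup. So $\tilde W$ preserves a real affine plane, on which it is a crystallographic group.

Since $X=\C^2/\tilde W$ is simply connected, $\tilde W$ is generated by point stabilizers. Since $X$ is smooth, these are generated by reflections, by the Chevalley--Shephard--Todd theorem. Hence $\tilde W$ is the affine Weyl group $Q^\vee\rtimes W$ of a reduced root system of rank two \cite[VI, \S2.5]{bourbaki}. Thus $Z=\mf h/Q^\vee$ and $H=W$. Multiplication by $\ell$ identifies $Z/V$ with $Z$, compatibly with $W$. So $F:Z/W\to Z/(V\rtimes W)$ is equivalent to $P_{\mf g}^\ell$ over $\C$, and hence over $\bar K$.

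The group $\hat A$ acts on the weight lattice $\Lambda=\mc O(Z)^*/\bar K^*$ and normalizes $W$. It permutes the roots, because $(1-s_\alpha)\Lambda=\Z\alpha$ for each reflection $s_\alpha$. This gives a homomorphism $\chi$ from $\Gal(\bar K/K)$ to the group of diagram automorphisms, which has order at most two. The pairing $V\times\Lambda/\ell\Lambda\to\mu_\ell$ is perfect and equivariant. So a Frobenius coset of $\mf p$ is exceptional if and only if none of its elements has the eigenvalue $q$ on $\Lambda/\ell\Lambda$.

In every case, the characteristic polynomials of these elements have the factors $\lambda-1$ and $\lambda+1$. The other irreducible factors are $\lambda^2+1$ for $A_1\times A_1$ with $\chi=-1$ and for $B_2$, the factor $\lambda^2+\chi\lambda+1$ for $A_2$, and $\lambda^2\pm\lambda+1$ for $G_2$. This gives the table.
\end{proof}

\section{The decomposable mappings}\label{sec:comp}
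In one variable, L\"uroth's theorem reduces Schur's problem to the indecomposable case. In two variables, singular surfaces may intervene. A normal affine surface which is a finite image of $\C^2$ is isomorphic to $\C^2/\Sigma$ for a finite group $\Sigma\subset\GL_2(\C)$ without reflections. This is due to Miyanishi and to Gurjar and Shastri \cite{gurjarshastri}.

\begin{theorem}\label{composition}
Let $F$ be a finite exceptional bivariate mapping over $K$ of degree greater than one. Then $F$ is a composition over $K$ of mappings as in Theorem~\ref{main}, unless it factors through a singular surface $\C^2/\Sigma$. The first alternative holds whenever $F$ permutes $(\mc O_K/\mf p^2)^2$ for infinitely many $\mf p$.
\end{theorem}
\begin{proof}
Choose a maximal chain of fields between $K(Y)$ and $K(X)$, and normalize $Y$ in each of them. Over $\C$, each surface obtained has the form $\C^2/\Sigma$. If all are smooth, then they are affine planes over $K$ \cite{kambayashi}. The successive maps are finite and indecomposable. They are exceptional because their composite is. So Theorem~\ref{main} applies to them.

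Suppose that one of these surfaces $X'$ is singular. Its unique singular point is $K$-rational. Let $\mf p$ be a large prime modulo which $F$ is a permutation. Frobenius preserves no component of $X\times_{X'}X$ other than the diagonal. By \eqref{eq:trace}, applied to $X\to X'$, it fixes a point of $X$ above the singular point. The Jacobian of $F$ vanishes there, since otherwise $X\to X'$ would be \'etale at this point. Reducing modulo a prime above $\mf p$, we find a critical point in $\F_q^2$. So $F$ is not injective modulo $\mf p^2$.
\end{proof}

\begin{remark}
The exceptional mappings $P_{\mf g}^\ell$ do satisfy the last hypothesis. Up to a unit, the Jacobian at the image of a point $t$ of the torus is $\ell^2\prod_{\alpha>0}(\alpha(t)^\ell-1)/(\alpha(t)-1)$, compare \cite{jacobian}. If this image lies in $\F_q^2$, then $t^q\in Wt$. When the criterion holds, the order of $t$ is therefore prime to $\ell$, and the Jacobian is nonzero for large $\mf p$. By Hensel's lemma, $P_{\mf g}^\ell$ is then a permutation modulo every power of $\mf p$.
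\end{remark}

We close with two counterexamples to the unrestricted expectation of \cite{exceptionality}. The first one shows that $\mf p^2$ cannot be replaced by $\mf p$ in Theorem~\ref{composition}. Take an elliptic curve over $\Q$ whose $5$-torsion field has Galois group $\GL_2(\F_5)$. Write the Latt\`es map of multiplication by $5$ as $P/Q$, with coprime binary forms of degree $25$. The mapping $F=(P,Q)$ is finite. For large $p$, it permutes $\F_p^2$ exactly when $P/Q$ permutes $\PP^1(\F_p)$ and $5\nmid p-1$. This means that Frobenius has neither an eigenvalue $\pm1$ nor determinant $1$ on the $5$-torsion.

The matrix $\operatorname{diag}(2,2)$ has this property, and $\operatorname{diag}(1,4)$ does not. They differ by an element of the commutator subgroup. So, by Chebotarev's theorem, $F$ is exceptional, but its set of primes is not given by congruences, even up to a finite set. Hence $F$ is not a composition over $\Q$ of automorphisms and mappings as in Theorem~\ref{main}.

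The second example shows that Theorem~\ref{main} needs finiteness. By \cite[Theorem~1.4]{gms}, there is an indecomposable $f\in\Q(x)$ of degree $28$, with geometric monodromy group $\PSL_2(8)$, which permutes $\PP^1(\F_p)$ for infinitely many $p$. We may assume that $f(\infty)=\infty$. Write $f=P/Q$ in lowest terms, and put
\[ h=x+Q(x)y,\qquad F(x,y)=\bigl(f(x)Q(h),\,h\bigr). \]
This is a polynomial mapping, since $Q(x)$ divides $Q(h)$. If $p$ is large and $f$ permutes $\PP^1(\F_p)$, then $Q$ has no root in $\F_p$, and so $F$ permutes $\F_p^2$. Moreover, $F$ is birationally equivalent to $(f(x),y)$. Thus $F$ is exceptional and indecomposable, although its degree is $28$ and its monodromy group is not solvable.

\end{document}
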